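\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\bp}[1]{BP\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{On the number of cells in a finite spectrum of type $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At every prime $p\ge5$, we show that the least number of cells in a finite $p$-local spectrum of type $n$ is $2^n$. In fact, such a spectrum has cells in at least $2^n$ different dimensions. If it has exactly $2^n$ cells, then its $BP$-homology is a shift of the quotient of $BP_*$ by an invariant regular sequence. The proof pairs finite spectra with \emph{fp} spectra to bound their $v_j$-torsion, and then cuts them at the gaps in their homology. At the primes $2$ and $3$ we obtain weaker exponential bounds.
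\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The basic chromatic invariant of a nonzero finite $p$-local spectrum $X$ is its \emph{type}, the least $n$ for which the Morava $K$-theory $K(n)_*X$ is nonzero. Mitchell showed that every type occurs \cite{mitchell}, using complexes with a very large number of cells. The periodicity theorem of Hopkins--Smith \cite{hopkinssmith} gives more economical examples. The cofiber of a $v_n$-self map of a type $n$ spectrum has type $n+1$ and twice as many cells, so starting from the sphere one arrives at generalized Moore spectra
\[\Sph/(p^{i_0},v_1^{i_1},\ldots,v_{n-1}^{i_{n-1}})\]
of type $n$ with $2^n$ cells.

Can one do better than doubling at each height? This is the chromatic counterpart of the total rank problem in commutative algebra, which asks whether any complex of free modules with nonzero, finite length homology can be smaller than a Koszul complex. Over a regular local ring of dimension $n$ and odd residue characteristic, Walker proved that a free \emph{resolution} of a nonzero finite length module has rank at least $2^n$ \cite{walker}. On the other hand, Iyengar--Walker found \emph{complexes} of rank less than $2^n$ for every $n\ge8$ \cite{iyengarwalker}. A cell structure on a finite spectrum is analogous to a complex, and need not give a resolution, so at odd primes the algebra suggests that there should be type $n$ spectra smaller than the generalized Moore spectra. We show that there are none when $p\ge5$.

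\begin{theorem}\label{thm:introcells}
Let $p\ge5$, and let $X$ be a finite $p$-local spectrum of type $n$. Then $H_d(X;\F_p)\neq0$ for at least $2^n$ different integers $d$. In particular, the least number of cells in a finite $p$-local spectrum of type $n$ is exactly $2^n$.
\end{theorem}

The hypothesis on $p$ does not depend on $n$. It is classical that the \emph{distance} between the top and bottom cells of $X$ grows exponentially with $n$; arguments of this kind go back to Johnson--Wilson \cite{johnsonwilson}. We are not aware of an earlier exponential bound on the \emph{number} of cells at any odd prime.

We also describe the spectra that attain the bound. Write $I_j=(p,v_1,\ldots,v_{j-1})$.

\begin{theorem}\label{thm:introequality}
Let $p\ge5$, and let $X$ be a finite $p$-local spectrum of type $n\ge1$ with $2^n$ cells. Then
\[BP_*X\cong\Sigma^dBP_*/(x_0,\ldots,x_{n-1})\]
for some integer $d$ and some invariant regular sequence with $x_0=p^{i_0}$ and $x_j\equiv v_j^{i_j}$ modulo $I_j$, where all $i_j\ge1$.
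\end{theorem}

Both theorems rest on a bound for torsion exponents that holds at every prime. Let $k(j)$ be connective Morava $K$-theory. Define the \emph{width} of $X$ to be the difference between the largest and smallest degrees in which $H_*(X;\F_p)$ is nonzero.

\begin{theorem}\label{thm:introexponent}
Let $p$ be any prime, let $m\ge1$, and let $X$ be a nonzero finite $p$-local spectrum of type $>m$ and width $\Delta$. Set
\[N=\left\lfloor\frac{\Delta-2}{2(p^m-1)}\right\rfloor.\]
Then $v_j^N$ annihilates $k(j)_*X$ for all $1\le j\le m$.
\end{theorem}

The point is that the denominator is the degree of $v_m$, even when $j$ is much smaller than $m$. Differentials in the Atiyah--Hirzebruch spectral sequence for $k(j)_*X$ can therefore cross only about a fraction $p^{j-m}$ of $X$.

At the two remaining primes, our argument does not reach the bound $2^n$. It gives the following.

\begin{theorem}\label{thm:introsmallprimes}
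A finite $p$-local spectrum of type $n$ has nonzero mod $p$ homology in at least $(8/5)^n$ different degrees if $p=3$, and in at least $(4/3)^n$ different degrees if $p=2$.
\end{theorem}

Our use of \emph{fp} spectra follows work of Carrick--Hill \cite{carrickhill}, which builds on an idea of Levy \cite{levy}. They rule out certain generalized Moore spectra by tensoring with \emph{fp} spectra, so that the homotopy groups become finite, and by comparing different \emph{fp} spectra through Koszul quotients of tensor powers of $BP$. We use a different numerical invariant: the top nonzero degree takes the place of the Euler characteristic.

\subsection{Notation and conventions}
\begin{enumerate}
\item All spectra, including $\Sph$ and $MU$, are localized at a prime $p$, which is arbitrary unless we say otherwise. We write $DX$ for the Spanier--Whitehead dual of $X$.
\item A finite spectrum $X$ has \emph{type $\ge n$}, or \emph{type $>n-1$}, if $K(i)_*X=0$ for all $0\le i<n$, where $K(0)=H\Q$. By \cite[Theorem 2.11]{ravenelloc}, it is enough to check $i=n-1$.
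\item We set $\mathcal{D}(X):=\{d\in\Z\mid H_d(X;\F_p)\ne0\}$. Finite spectra are given minimal cell structures, with $\dim H_d(X;\F_p)$ cells of dimension $d$.
\item We write $v_0=p$ and use Araki's generators $v_i\in BP_*$, of degree $|v_i|=2(p^i-1)$. We fix a presentation $MU_*=\Z_{(p)}[v_1,v_2,\ldots][\mathbf{y}]$, where $\mathbf{y}$ is a list of polynomial generators that generates the kernel of Quillen's map $MU_*\to BP_*$.
\item For $m\ge-1$ and $j\ge1$, we use the $MU$-modules
\[\bp{m}:=MU/(\mathbf{y},v_i\mid i>m),\qquad k(j):=MU/(\mathbf{y},v_i\mid i\ge0,\ i\ne j).\]
Thus $\bp{-1}=H\F_p$ and $K(j)=v_j^{-1}k(j)$.
\end{enumerate}

\section{Outline of results and methods}

Following Mahowald--Rezk \cite{MR}, a bounded below $p$-complete spectrum $E$ is \emph{fp of type $\le m$} if $\pi_*(E\otimes X)$ is a finite group for every finite spectrum $X$ of type $>m$. We will only need the most basic examples, which are the completions of the spectra $\bp{m}$.

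\subsection{Testing against \emph{fp} spectra} Any invariant of finite graded groups becomes an invariant of $X$ once an \emph{fp} spectrum has been chosen, and a relation between two \emph{fp} spectra becomes a constraint on $X$. In \cite{carrickhill}, the invariant is the alternating sum of lengths, and the relations are among the fixed points of quotients of norms of Real bordism. One of the main steps there uses formal group law identities in a tensor power of $BP$ to pass from the nilpotence of one family of classes on a finite spectrum to the nilpotence of another. Our argument has a similar step, which keeps track of exponents. We do not need the group actions.

Let $X$ have type $>m$ and width $\Delta$. Since $\bp{m}_*(X\otimes DX)$ is finite, it has a top degree, and this is less than $\Delta$ (Proposition \ref{prop:topdegree}). Hence $v_m^N$ maps to zero in it once $N$ is about $\Delta/|v_m|$. The following operation carries this vanishing down to every lower height without changing $N$.

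\begin{theorem}\label{thm:outlineoperation}
For $1\le j\le m$ and $N\ge0$, there is a map of spectra
\[\theta:\bp{m}\to\Sigma^{N(|v_m|-|v_j|)}k(j)\]
that sends $v_m^N$ to $v_j^N$.
\end{theorem}

We construct $\theta$ by factoring it through a Koszul quotient of $BP\otimes BP$. The algebra is in Section \ref{sec:algebra}, and its realization is in Section \ref{sec:operation}.

\begin{remark}
Operations on $BP$ itself that turn powers of $v_m$ into powers of $v_j$ are classical. They underlie Landweber's analysis of invariant regular ideals \cite{landweber}, and the theorem of Johnson--Yosimura that a $v_m$-torsion comodule is $v_j$-torsion for $j<m$ \cite{johnsonyosimura}. Theorem \ref{thm:introexponent} is a quantitative relative of the latter. What we need in addition is that the operation is defined on the \emph{fp} spectrum $\bp{m}$, where powers of $v_m$ vanish for degree reasons.
\end{remark}

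\subsection{Cutting at gaps} A \emph{gap} of $X$ is a pair $a<b$ of consecutive elements of $\mathcal{D}(X)$, and its \emph{length} is $b-a$. We allow gaps of length $1$, so the lengths of the gaps add up to the width $\Delta$. Each gap cuts $X$ into a skeleton and a quotient.

Suppose that $X$ has type $n$. In Section \ref{sec:exponents} we show, roughly, that cutting at gaps longer than $\Delta/p^r$ produces pieces of type $\ge n-r$. If $\mathcal{D}(X)$ has at most $2^n$ elements, then by induction there are at most $2^r-1$ such gaps. If moreover no gap is longer than $\Delta/p$, the total length of the gaps is at most about
\[\Delta\cdot\sum_{r\ge2}(2^r-1)\Big(\frac1{p^{r-1}}-\frac1{p^r}\Big)=\Delta\cdot\frac{3p-2}{p(p-2)},\]
where we have taken $p$ odd. This is less than $\Delta$ when $p\ge5$. So there must be a gap longer than $\Delta/p$, and it cuts $X$ into two pieces of type $\ge n-1$. Section \ref{sec:counting} carries out this count exactly.

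Applying Theorem \ref{thm:introcells} to a cofiber gives a Whitehead theorem for a single Morava $K$-theory.

\begin{corollary}
Let $p\ge5$, and let $f:X\to Y$ be a map of finite spectra that together have fewer than $2^{n+1}$ cells. If $K(n)_*f$ is an isomorphism, then $f$ is an equivalence.
\end{corollary}

\subsection{Comparison with $BP$-modules} Theorem \ref{thm:introcells} cannot be proved by regarding $BP\otimes X$ only as a finite cell $BP$-module with $I_n$-torsion homotopy groups.

\begin{example}
Choose a positive integer $e$ divisible by $|v_1|,\ldots,|v_{n-1}|$, and set $a_i=e/|v_i|$. The $BP$-module
\[BP/(p,v_1^{a_1},\ldots,v_{n-1}^{a_{n-1}})\]
has $I_n$-torsion homotopy groups. Its cells lie in the dimensions $k(e+1)$ and $k(e+1)+1$ for $0\le k<n$, so only $2n$ dimensions occur.
\end{example}

The exponents in this example decrease geometrically. The operation $\theta$, which is not linear over $MU$ when $j<m$ and $N>0$, excludes such behavior for finite spectra.

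\subsection{Questions}
\begin{enumerate}
\item Does Theorem \ref{thm:introcells} hold at the primes $2$ and $3$? The statement about cells and the statement about dimensions may have different answers there.
\item Must $K(n)_*X$ have rank at least $2^n$ when $X$ has type $n$? This rank is at most the number of cells.
\item Is every spectrum as in Theorem \ref{thm:introequality} an iterated cofiber of self maps? Our proof writes it as the cofiber of a map between two spectra that have the same $BP$-homology up to a shift, but does not show that these two spectra are shifts of one another.
\end{enumerate}

\section{A quotient of $BP_*BP$}\label{sec:algebra}
This section contains the algebra behind Theorem \ref{thm:outlineoperation}. Fix $1\le j\le m$. Write $v:=v_j$, and set
\[A:=\F_p[v]\otimes_{BP_*}BP_*BP=\F_p[v,t_1,t_2,\ldots],\]
where the tensor product uses the left unit, and $BP_*\to\F_p[v]$ sends $v_i$ to zero for $i\ne j$. We also write $\eta_R:BP_*\to A$ for the map induced by the right unit, and we set $t_0=1$.

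\begin{lemma}\label{lem:rightunit}
For each $i\ge j$, there is a homogeneous element $w_i\in A$ with
\[\eta_R(v_i)=vw_i\qquad\text{and}\qquad w_i\equiv t_{i-j}^{p^j}\pmod v.\]
\end{lemma}
\begin{proof}
The ideal $(p,v_1,v_2,\ldots)$ is invariant, so every $\eta_R(v_i)$ lies in the ideal $(v)\subset A$. Ravenel's formula for the right unit \cite[Theorem 4.3.1]{greenbook} says that
\[{\sum_{a,b\ge0}}^{\!F}\,t_a\,\eta_R(v_b)^{p^a}={\sum_{a,b\ge0}}^{\!F}\,v_a\,t_b^{p^a}\]
in $BP_*BP$, where $F$ is the universal $p$-typical formal group law. In $A$, each term on either side is divisible by $v$. Since $F(x,y)\equiv x+y$ modulo $xy$, the formal sums become ordinary sums modulo $v^2$. The terms on the left with $a>0$ are divisible by $v^2$, and the terms on the right with $a\neq j$ are zero. Thus
\[\sum_b\eta_R(v_b)\equiv\sum_bv\,t_b^{p^j}\pmod{v^2},\]
and we compare the components of degree $|v_i|$.
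\end{proof}

\begin{proposition}\label{prop:quotientring}
The sequence $w_{m+1},w_{m+2},\ldots$ is regular in $A$. The quotient
\[C:=A/(w_{m+1},w_{m+2},\ldots)\]
has the following properties.
\begin{enumerate}
\item For $i>m$, the element $\eta_R(v_i)$ is zero in $C$.
\item For each $N\ge0$, the $\F_p[v]$-module $C$ is free on a homogeneous basis that contains $w_m^N$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:rightunit}, the elements $w_i$ for $i>m$ reduce modulo $v$ to powers of distinct polynomial generators. So $v,w_{m+1},\ldots,w_k$ is a regular sequence for every $k$. Its terms are homogeneous of positive degree, so it remains regular after any permutation. This shows that $w_{m+1},\ldots,w_k$ is regular and that $v$ is a nonzerodivisor on the quotient by it. Passing to the colimit over $k$, we see that $v$ is a nonzerodivisor on $C$.

Property (1) holds because $\eta_R(v_i)=vw_i$. For (2), the graded $\F_p[v]$-module $C$ is bounded below and has no $v$-torsion, so any homogeneous lift of a homogeneous basis of
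\[C/v=\F_p[t_1,t_2,\ldots]/(t_l^{p^j}\mid l>m-j)\]
is a basis of $C$. The element $w_m^N$ reduces to $t_{m-j}^{Np^j}$, which is nonzero.
\end{proof}

\section{An operation from $\bp{m}$ to $k(j)$}\label{sec:operation}
We now realize the ring $C$ by a spectrum with two $MU$-module structures. It receives a map from $\bp{m}$ by means of one structure, and it splits into copies of $k(j)$ by means of the other.

\subsection{Koszul quotients} Let $T$ be an $\mathbb{E}_\infty$-ring, and let $\mathbf{z}=(z_1,z_2,\ldots)$ be a countable list of homogeneous elements of $\pi_*T$. For a $T$-module $P$, set
\[P/\mathbf{z}:=\mathrm{colim}_k\ P\otimes_TT/z_1\otimes_T\cdots\otimes_TT/z_k.\]
This does not depend on the order of the list. If $\mathbf{z}$ is a regular sequence on $\pi_*P$, then $\pi_*(P/\mathbf{z})=(\pi_*P)/(\mathbf{z})$. We say that $z\in\pi_*T$ \emph{acts trivially} on a $T$-module $M$ if multiplication by $z$ is nullhomotopic as a map of $T$-modules. The next two lemmas are standard; compare \cite[Chapter V]{EKMM} and \cite{strickland}.

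\begin{lemma}\label{lem:actstrivially}
Suppose that $\pi_*T$ is an integral domain concentrated in even degrees, and that each $z_i$ is nonzero. Then every homogeneous element of the ideal $(\mathbf{z})$ acts trivially on $T/\mathbf{z}$.
\end{lemma}
\begin{proof}
Let $z=z_i$ have degree $d$. The homotopy of $T/z$ is even, and there is an exact sequence
\[0=\pi_{2d+1}(T/z)\to[\Sigma^dT/z,T/z]_T\to\pi_d(T/z).\]
Multiplication by $z$ maps to zero in the last group, so $z$ acts trivially on $T/z$. It then acts trivially on $T/\mathbf{z}$, which has $T/z$ as a tensor factor. Sums and multiples of elements that act trivially also act trivially.
\end{proof}

\begin{lemma}\label{lem:extension}
If each $z_i$ acts trivially on a $T$-module $M$, then every map of $T$-modules $P\to M$ extends over $P\to P/\mathbf{z}$.
\end{lemma}
\begin{proof}
Suppose we have an extension $f:P/(z_1,\ldots,z_{k-1})\to M$. Then $f\circ z_k\simeq z_k\circ f\simeq0$, so $f$ extends over $P/(z_1,\ldots,z_k)$. These successive extensions give a map out of the sequential colimit.
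\end{proof}

\subsection{Construction of the operation} We apply these lemmas to $T:=MU\otimes MU$ and to $MU$. The ring $\pi_*T$ is polynomial over $\Z_{(p)}$ on even generators, and the two units $\eta_L,\eta_R:MU\to T$ are maps of $\mathbb{E}_\infty$-rings.

\begin{proof}[Proof of Theorem \ref{thm:outlineoperation}]
We have
\[T/(\eta_L\mathbf{y},\eta_R\mathbf{y})=BP\otimes BP,\]
with homotopy groups $(\pi_*T)/(\eta_L\mathbf{y},\eta_R\mathbf{y})=BP_*BP$. The elements $\eta_L(v_i)$, for $i\ge0$ and $i\ne j$, form a regular sequence on $BP_*BP$ with quotient $A$. For $i>m$, choose a homogeneous lift $\tilde w_i\in\pi_*T$ of $w_i\in A$, and define
\[Q:=T/\big(\eta_L\mathbf{y},\ \eta_R\mathbf{y},\ \eta_L(v_i)\text{ for }i\ne j,\ \tilde w_i\text{ for }i>m\big).\]
By Proposition \ref{prop:quotientring}, we have $\pi_*Q=C$. The elements listed are nonzero and generate the kernel of $\pi_*T\to C$. By Lemma \ref{lem:actstrivially}, every homogeneous element of this kernel acts trivially on $Q$.

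First regard $Q$ as an $MU$-module through $\eta_R$. The elements of $\mathbf{y}$ act trivially, and so do the $v_i$ for $i>m$, by Proposition \ref{prop:quotientring}(1). By Lemma \ref{lem:extension}, the class $1\in\pi_0Q$ extends to a map of $MU$-modules $\phi:\bp{m}\to Q$. It satisfies
\[\phi(v_m^N)=\eta_R(v_m)^N=v^Nw_m^N.\]

Now regard $Q$ as an $MU$-module through $\eta_L$. The elements of $\mathbf{y}$ and the $v_i$ for $i\ne j$ act trivially. Choose a basis $\mathcal{B}$ of $C$ as in Proposition \ref{prop:quotientring}(2). By Lemma \ref{lem:extension}, each $b\in\mathcal{B}$ extends to a map of $MU$-modules $\Sigma^{|b|}k(j)\to Q$. The resulting map
\[\bigoplus_{b\in\mathcal{B}}\Sigma^{|b|}k(j)\to Q\]
is an isomorphism on homotopy groups. Let $\pi$ be the projection from $Q$ to the summand indexed by $w_m^N$, an element of degree $N(|v_m|-|v_j|)$. Then $\pi(v^Nw_m^N)=v_j^N$, and we take $\theta=\pi\circ\phi$.
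\end{proof}

\section{Torsion exponents of finite spectra}\label{sec:exponents}
Here we prove Theorem \ref{thm:introexponent}, in a slightly stronger form that passes to suitable skeleta.

\subsection{The top degree} Set $\sigma_m:=\sum_{i=0}^m(|v_i|+1)$. The proof of the following uses the tower of Johnson--Wilson \cite{johnsonwilson}.

\begin{proposition}\label{prop:topdegree}
Let $Z$ be a nonzero finite spectrum of type $>m$ with cells in dimensions $\le e$. Then $\bp{m}_dZ=0$ for $d>e-\sigma_m$. In particular, the width of $Z$ is at least $\sigma_m$.
\end{proposition}
\begin{proof}
For $-1\le i\le m$, the graded group $\bp{i}_*Z$ is finite. Indeed, the finite spectra with finite $\bp{i}$-homology form a thick subcategory. It contains a generalized Moore spectrum of type $i+1$, and so it contains $Z$ by the thick subcategory theorem \cite{hopkinssmith}. The group $\bp{i}_*Z$ is also nonzero in the dimension of the bottom cell of $Z$. Let $\tau_i$ be the largest degree in which it is nonzero, so that $\tau_{-1}\le e$.

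For $0\le i\le m$, there is a nonzero class in $\bp{i}_{\tau_i}Z$ killed by $v_i$. When $i>0$ any nonzero class will do, and when $i=0$ we take a class of order $p$. By the cofiber sequence
\[\Sigma^{|v_i|}\bp{i}\xrightarrow{v_i}\bp{i}\to\bp{i-1},\]
this class is the boundary of a class in $\bp{i-1}_*Z$ of degree $\tau_i+|v_i|+1$. Therefore $\tau_i+|v_i|+1\le\tau_{i-1}$. Adding these inequalities gives $\tau_m\le e-\sigma_m$. The last claim follows because $\tau_m$ is at least the dimension of the bottom cell.
\end{proof}

\subsection{Passing to lower heights}

\begin{definition}
Let $E$ be a spectrum and $X$ a finite spectrum. A class $x\in\pi_dE$ \emph{vanishes on $X$} if the map $x\otimes X:\Sigma^dX\to E\otimes X$ is nullhomotopic.
\end{definition}

\begin{lemma}\label{lem:vanishing}
Let $X$ be a finite spectrum.
\begin{enumerate}
\item If $E_d(X\otimes DX)=0$, then every class in $\pi_dE$ vanishes on $X$.
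\item If $x\in\pi_*E$ vanishes on $X$, then so does $f(x)$ for every map of spectra $f:E\to E'$.
\item If $v_j^N\in\pi_*k(j)$ vanishes on $X$, then $v_j^N$ annihilates $k(j)_*X$, and $K(j)_*X=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because $[\Sigma^dX,E\otimes X]=E_d(X\otimes DX)$. Part (2) holds because $f(x)\otimes X$ factors through $x\otimes X$.

For (3), Lemmas \ref{lem:actstrivially} and \ref{lem:extension} show that the identity of $k(j)$ extends to a map of $MU$-modules $k(j)\otimes_{MU}k(j)\to k(j)$. Let $\mu:k(j)\otimes k(j)\to k(j)$ be the induced map. Then multiplication by $v_j^N$ on $k(j)\otimes X$ is the composite
\[k(j)\otimes\Sigma^{N|v_j|}X\xrightarrow{k(j)\otimes v_j^N\otimes X}k(j)\otimes k(j)\otimes X\xrightarrow{\mu\otimes X}k(j)\otimes X,\]
whose first map is null. Inverting $v_j$ gives $K(j)_*X=0$.
\end{proof}

For the rest of this section, let $m\ge1$, let $X$ be a nonzero finite spectrum of type $>m$ and width $\Delta$, and set $N=\lfloor(\Delta-2)/|v_m|\rfloor$. Proposition \ref{prop:topdegree} gives $\Delta\ge\sigma_m\ge|v_m|+2$, so
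\begin{equation}\label{eq:N}
N\ge1\qquad\text{and}\qquad N|v_m|+2\le\Delta.
\end{equation}

\begin{theorem}\label{thm:exponent}
For all $1\le j\le m$, the class $v_j^N\in\pi_*k(j)$ vanishes on $X$.
\end{theorem}
\begin{proof}
The spectrum $X\otimes DX$ is nonzero, has type $>m$, and has cells in dimensions $\le\Delta$. By the choice of $N$,
\[N|v_m|>\Delta-2-|v_m|\ge\Delta-\sigma_m.\]
Proposition \ref{prop:topdegree} and Lemma \ref{lem:vanishing}(1) show that $v_m^N\in\pi_*\bp{m}$ vanishes on $X$. Now apply Lemma \ref{lem:vanishing}(2) to the map $\theta$ of Theorem \ref{thm:outlineoperation}.
\end{proof}

Together with Lemma \ref{lem:vanishing}(3), this proves Theorem \ref{thm:introexponent}.

\subsection{Long gaps} Keeping the same $X$ and $N$, set
\[\ell_j:=N|v_j|+1\qquad(0\le j\le m),\]
so that $1=\ell_0<\ell_1<\cdots<\ell_m$.

\begin{proposition}\label{prop:gap}
Let $0\le j\le m$, and let $a<b$ be a gap of $X$ with $b-a>\ell_j$. Then the $a$-skeleton $X'$ of $X$ has type $>j$.
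\end{proposition}
\begin{proof}
Consider the cofiber sequence
\[\Sigma^{-1}X''\to X'\xrightarrow{\iota}X\to X'',\]
in which $X''$ has cells in dimensions $\ge b$. Since $b-1>a$, the first map is zero on rational homology. So $\iota$ is injective on rational homology, and $K(0)_*X'=0$.

Now let $1\le i\le j$, and consider
\[v_i^N\otimes X':\Sigma^{N|v_i|}X'\to k(i)\otimes X'.\]
Its composite with $k(i)\otimes\iota$ factors through $v_i^N\otimes X$, which is null by Theorem \ref{thm:exponent}. It therefore lifts to a map
\[\Sigma^{N|v_i|}X'\to k(i)\otimes\Sigma^{-1}X''.\]
The target has no homotopy below degree $b-1$, whereas the source has cells in dimensions at most
\[a+N|v_i|\le a+\ell_j-1<b-1.\]
Hence the lift is null, and $v_i^N$ vanishes on $X'$. By Lemma \ref{lem:vanishing}(3), $K(i)_*X'=0$.
\end{proof}

\begin{corollary}\label{cor:pieces}
Let $0\le j\le m$, and let $a_j$ be the number of gaps of $X$ of length greater than $\ell_j$. Then $X$ has a filtration by skeleta with $a_j+1$ nonzero subquotients $Y$, each of type $>j$, such that the sets $\mathcal{D}(Y)$ partition $\mathcal{D}(X)$.
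\end{corollary}
\begin{proof}
Take the skeleta at these gaps, together with $0$ and $X$. They all have type $>j$, and hence so do the successive quotients. The last claim holds because the cell structure is minimal.
\end{proof}

\section{Counting cells}\label{sec:counting}
It remains to compare the number of long gaps with their total length.

\subsection{The lower bound} We treat all primes at once. Set
\[c:=\begin{cases}4/3&p=2,\\ 8/5&p=3,\\ 2&p\ge5.\end{cases}\]
In each case $1<c\le2$, $c<p$, and $(p-1)c^2\le(p+1)(p-c)$. Summing two geometric series, the last inequality becomes
\begin{equation}\label{eq:series}
(p-1)\sum_{r\ge2}\frac{c^r-1}{p^r}=\frac{(p-1)c^2}{p(p-c)}-\frac1p\le1.
\end{equation}

\begin{theorem}\label{thm:count}
Let $X$ be a nonzero finite spectrum of type $\ge n$.
\begin{enumerate}
\item We have $|\mathcal{D}(X)|\ge c^n$.
\item If $n\ge2$ and $|\mathcal{D}(X)|\le c^n$, then $X$ has a skeleton $X'$ such that $X'$ and $X/X'$ are both nonzero and of type $\ge n-1$.
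\end{enumerate}
\end{theorem}
\begin{proof}
We induct on $n$. The case $n=0$ is clear. If $\mathcal{D}(X)$ has one element, then $X$ is a sum of spheres and has type $0$, which settles the case $n=1$.

Let $n=m+1\ge2$, and assume (1) for all smaller values of $n$. It is enough to prove (2). Indeed, if $|\mathcal{D}(X)|\le c^n$, then (2) and the inductive hypothesis give
\[|\mathcal{D}(X)|=|\mathcal{D}(X')|+|\mathcal{D}(X/X')|\ge2c^{n-1}\ge c^n.\]

Suppose then that $|\mathcal{D}(X)|\le c^{m+1}$. We use the numbers $\Delta$, $N$, $\ell_j$ and $a_j$ of Section \ref{sec:exponents}. Let $s=|\mathcal{D}(X)|-1$ be the total number of gaps, so that
\begin{equation}\label{eq:s}
1\le s\le c^{m+1}-1.
\end{equation}
For $0\le j\le m-1$, Corollary \ref{cor:pieces} and the inductive hypothesis give $(a_j+1)c^{j+1}\le|\mathcal{D}(X)|$, and so
\begin{equation}\label{eq:aj}
a_j\le c^{m-j}-1.
\end{equation}

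By Corollary \ref{cor:pieces}, it suffices to show that $a_{m-1}\ge1$. Assume instead that every gap has length at most $\ell_{m-1}$. Since $\ell_0=1$, the length $g$ of any gap then satisfies
\[g\le1+\sum_{\substack{0\le j\le m-2\\ \ell_j<g}}(\ell_{j+1}-\ell_j).\]
We have $\ell_{j+1}-\ell_j=2N(p-1)p^j$. Adding over all gaps, using (\ref{eq:aj}), and substituting $r=m-j$, we find that
\begin{equation}\label{eq:width}
\Delta\le s+NS,\qquad\text{where}\quad S:=2(p-1)\sum_{r=2}^m(c^r-1)p^{m-r}.
\end{equation}
When $m=1$, the sum is empty.

By (\ref{eq:series}), extending the sum that defines $S$ over all $r\ge2$ gives at most $2p^m$. By (\ref{eq:s}), the terms that we have added contribute
\[2(p-1)\sum_{r>m}(c^r-1)p^{m-r}\ge2s\cdot(p-1)\sum_{r>m}p^{m-r}=2s.\]
Therefore $S\le2p^m-2s=|v_m|-2(s-1)$. As $N\ge1$ and $s\ge1$, the inequality (\ref{eq:width}) now gives
\[\Delta\le s+N|v_m|-2(s-1)\le N|v_m|+1.\]
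This contradicts (\ref{eq:N}).
\end{proof}

Part (1) proves Theorem \ref{thm:introsmallprimes} and the lower bound in Theorem \ref{thm:introcells}. That bound is attained at every height by an iterated cofiber of $v_i$-self maps \cite{hopkinssmith}, which completes the proof of Theorem \ref{thm:introcells}.

\subsection{The case of equality} For $n\ge1$, call a sequence $x_0,\ldots,x_{n-1}$ of homogeneous elements of $BP_*$ \emph{standard} if $x_0=p^{i_0}$ and $x_j\equiv v_j^{i_j}$ modulo $I_j$, with all $i_j\ge1$. As usual, it is \emph{invariant} if each of the ideals $(x_0,\ldots,x_j)$ is invariant.

\begin{lemma}\label{lem:standard}
A standard sequence $x_0,\ldots,x_{n-1}$ is regular, and $v_n$ is a nonzerodivisor on $BP_*/(x_0,\ldots,x_{n-1})$.
\end{lemma}
\begin{proof}
Choose $k\ge n$ so that all the $x_j$ lie in $P=\Z_{(p)}[v_1,\ldots,v_k]$. Since $BP_*$ is free over $P$, we may work in $P$. For $1\le j\le n$, the ideal $(x_0,\ldots,x_{j-1})$ has $j$ generators, and its radical is the prime $I_j$, of height $j$. The ring $P$ is Cohen--Macaulay, so $I_j$ is the only associated prime of this ideal. It remains to note that $x_j\notin I_j$ for $j<n$, and that $v_n\notin I_n$.
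\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:introequality}]
We induct on $n$. A rationally acyclic nonzero spectrum with two cells is a shift of a Moore spectrum $\Sph/p^{i_0}$, so we may take $n\ge2$. Theorem \ref{thm:count}(2) gives a cofiber sequence
\[\Sigma^{-1}X''\xrightarrow{f}X'\to X\to X'',\]
where $X'$ is a skeleton, and $X'$ and $X''$ are nonzero of type $\ge n-1$. By Theorem \ref{thm:count}(1), each of them has exactly $2^{n-1}$ cells and has type exactly $n-1$. By induction, $f$ induces a map
\[f_*:\Sigma^eBP_*/J''\to\Sigma^dBP_*/J',\]
where $J'$ and $J''$ are generated by invariant standard sequences of length $n-1$. Let $x\in BP_*$ be a homogeneous lift of $f_*(1)$.

Since $X$ has type $n$, we have $v_{n-1}^{-1}BP_*X=0$ by \cite[Theorem 2.1]{ravenelloc}. So $f_*$ becomes an isomorphism after inverting $v_{n-1}$. Comparing annihilators, we see that $J'$ and $J''$ generate the same ideal of $v_{n-1}^{-1}BP_*$. By Lemma \ref{lem:standard}, both $BP_*/J'$ and $BP_*/J''$ embed in their localizations. It follows that $J'=J''$ and that $f_*$ is injective, so
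\[BP_*X\cong\Sigma^dBP_*/(J',x).\]

The element $x$ is a unit in $v_{n-1}^{-1}BP_*/J'$, and hence in the quotient
\[v_{n-1}^{-1}BP_*/I_{n-1}=\F_p[v_{n-1}^{\pm1},v_n,v_{n+1},\ldots].\]
After multiplying $x$ by a unit of $\Z_{(p)}$, we therefore have $x\equiv v_{n-1}^i$ modulo $I_{n-1}$ for some $i\ge0$. If $i$ were zero, then $x$ would be a unit of $\Z_{(p)}$ and $BP_*X$ would vanish, so $i\ge1$. Appending $x$ to the generators of $J'$ gives a standard sequence, which is regular by Lemma \ref{lem:standard}. Finally, the generator of $BP_*X$ is primitive for degree reasons, so its annihilator $(J',x)$ is invariant.
\end{proof}

\end{document}
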